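\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pt}{/\!\!/}

\begin{document}
\title[Gaussian density and the instability of Einstein metrics]{Gaussian density, stochastic holonomy, and the instability of Einstein metrics in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
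We show that a simply connected positive Einstein manifold of large dimension $n$ is either round or unstable under the Ricci flow as soon as its Gaussian density exceeds $n^{-1/2+\varepsilon}\sqrt{\log(3+\kappa)}$. Here $\Ric=g$ and $-\kappa$ is a lower bound for the sectional curvature. In the unstable case there are at least $(1-\varepsilon)n$ destabilising directions. Complex projective space shows that the exponent $-1/2$ is sharp, and real projective space shows that simple connectivity is necessary. The proof uses Perelman's entropy to bound the information carried by the holonomy of Brownian bridges.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

In 2004 Cao, Hamilton, and Ilmanen \cite{CHI} proposed two ways of sorting the singularity models of the Ricci flow. The first is stability, which should single out the models that occur generically. The second is the Gaussian density $\Theta=e^{\nu}$, where $\nu$ is Perelman's entropy \cite{Per}; since $\nu$ increases along the flow, a model can only decay to one of higher density. For a closed Einstein manifold $(M^n,g)$, which we always normalise so that $\Ric(g)=g$, the density is
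\[
\Theta(M)=\frac{\vol(M,g)}{(2\pi e)^{n/2}}.
\]
The round sphere has the largest density in each dimension, and $\Theta(\mathbb S^n)\to\sqrt{2/e}$. So, up to a bounded factor, $\Theta(M)$ is the ratio of the volume of $M$ to that of the sphere. The sphere is stable, and it is natural to ask how far down the list one must go to meet the next stable, simply connected Einstein manifold.

Most instability theorems depend on symmetry or on a special geometric structure; see \cite{SS} for a survey. Cao and He \cite{CH} studied the linear stability of the compact symmetric spaces. Kr\"oncke \cite{Kr1} found that the Fubini--Study metric on $\mathbb{CP}^{k}$, $k>1$, though neutrally linearly stable, is dynamically unstable, and Hall, Murphy, and Waldron \cite{HMW} extended this to the Grassmannians $Gr_k(\mathbb C^l)$ with $l\neq 2k$. These last results concern conformal perturbations generated by eigenfunctions of the Laplacian. We show that in high dimensions such perturbations destabilise Einstein metrics with no special structure at all, even when their density is very small.

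\begin{theorem}\label{ThmMain}
For every $\varepsilon\in(0,1)$ there is an $n_0(\varepsilon)$ with the following property. Let $(M^n,g)$ be a closed, simply connected Einstein manifold with $\Ric(g)=g$ and $n\geq n_0$, and let $\kappa\geq0$ be such that all sectional curvatures are at least $-\kappa$. Suppose that
\begin{equation}\label{hyp}
\Theta(M)\geq n^{-\frac12+\varepsilon}\sqrt{\log(3+\kappa)}.
\end{equation}
Then $-\Delta$ has at least $(1-\varepsilon)n$ eigenvalues, counted with multiplicity, in $(1,1+\varepsilon]$. Consequently, either $(M,g)$ is the round sphere, or the second variation of $\nu$ is positive on a space of dimension at least $(1-\varepsilon)n$ and $g$ is dynamically unstable.
\end{theorem}

The curvature enters very weakly. For example, the right-hand side of (\ref{hyp}) tends to zero for small $\varepsilon$ even when $\kappa=\exp(n^{0.99})$. The exponent $-\frac12$ cannot be lowered, since the Fubini--Study metric has first eigenvalue $2$, is not linearly unstable \cite{CHI,CH}, and satisfies
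\begin{equation}\label{FS}
\Theta(\mathbb{CP}^{k})=\frac{(k+1)^k}{k!\,e^k}\sim\frac{e}{\sqrt{\pi n}},\qquad n=2k.
\end{equation}
Thus, to leading order and subject to the curvature bound, complex projective space comes directly after the sphere.

\begin{theorem}\label{ThmFS}
Let $\kappa_n\geq 0$ satisfy $\log(3+\kappa_n)=n^{o(1)}$. Let $\nu_n$ be the supremum of $\nu$ over the closed, simply connected, non-round Einstein $n$-manifolds with $\Ric(g)=g$ and $\sec\geq-\kappa_n$ which are not linearly unstable. Then
\[
\nu_n\leq-\left(\tfrac12-o(1)\right)\log n,
\]
and $\nu_n/\log n\to-\frac12$ as $n\to\infty$ through even values.
\end{theorem}

Two earlier results are close to these. By the work of Colding \cite{Col} and Petersen \cite{Pet}, a manifold with $\Ric\geq g$ has $n+1$ eigenvalues near the Lichnerowicz bound if its volume is at least $1-\delta(n)$ times that of the sphere. For the Einstein manifolds in Theorem \ref{ThmMain}, almost all of these eigenvalues persist for volume ratios which tend to zero. Secondly, Fujita \cite{Fuj} proved that $\mathbb{CP}^k$ has the largest volume among K\"ahler--Einstein Fano manifolds. These are simply connected and have first eigenvalue at least $2$, so Theorem \ref{ThmFS} can be read as an asymptotic, purely Riemannian counterpart of his theorem.

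The fundamental group has to play a role in any proof. Real projective space is stable, its first eigenvalue exceeds $2$, and its density tends to $1/\sqrt{2e}$. Our method is to study parallel transport along Brownian paths that run for a time of order $\log n$. We show that, given the endpoint, the transport is determined to an accuracy of about $n^{-1/2}$ by about $\log(1/\Theta)$ units of information. The values it can take form a coset of an approximate subgroup of $O(n)$, which is $\{\pm1\}$ for $\mathbb{RP}^n$ and $U(1)$ for $\mathbb{CP}^k$. On a simply connected manifold this approximate group must be connected in a coarse sense. If it is not close to the trivial group, it therefore has about $\sqrt n$ distinguishable elements, which (\ref{hyp}) forbids. Hence the tangent bundle has an almost parallel frame, and this produces the eigenfunctions.

The entropy identity from which we start is the Einstein case of Bamler's formula for the pointed Nash entropy \cite{Bam}; Chow and Koirala \cite{CK} develop its interpretation in terms of Fisher information. The search for a gap among the holonomies of loops goes back to Gromov's work on almost flat manifolds \cite{Gro}.

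We do not know whether the factor involving $\kappa$ can be removed from (\ref{hyp}), and we have not computed $n_0$. The theorems do not address non-Einstein solitons, or the dynamical stability of neutrally linearly stable metrics.

\section{Background}\label{sec:2}

Throughout, $(M^n,g)$ is closed and connected with $\Ric(g)=g$, and
\[
\Lambda=-\nu(g)=-\log\Theta(M).
\]
We write $m$ for the Riemannian measure scaled to have mass one, and $K_t(x,y)$ for the kernel of $e^{t\Delta}$ with respect to $m$. The letters $C$ and $c$ denote positive absolute constants; in particular, they never depend on $n$.

\subsection{Stability}\label{sec:2.1}
The metric $g$ is \emph{linearly unstable} if the second variation of $\nu$ is positive in some direction. It is \emph{dynamically unstable} if a non-trivial ancient normalised Ricci flow converges to it, modulo diffeomorphisms, as $t\to-\infty$. Kr\"oncke \cite{Kr1,Kr2} proved that the latter holds whenever $g$ is not a local maximum of $\nu$. So linear instability implies dynamical instability.

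By \cite{CHI}, on divergence-free tensors which are $L^2$-orthogonal to $g$, the second variation is a positive multiple of $\int\langle(\Delta_L+2)h,h\rangle$, where $\Delta_L$ is the Lichnerowicz Laplacian. If $\Delta f=-\lambda f$ with $\lambda>0$, then
\[
h_f=(\Delta f)g-\Hess f+fg
\]
is such a tensor, and $\Delta_Lh_f=-\lambda h_f$. Its trace is $(n-(n-1)\lambda)f$. By Obata's theorem \cite{Ob}, $f\mapsto h_f$ is therefore injective unless $M$ is the round sphere. We obtain the following criterion.

\begin{lemma}[Cao--Hamilton--Ilmanen \cite{CHI}]\label{LemCHI}
If $(M,g)$ is not the round sphere and $-\Delta$ has $k$ eigenvalues in $(0,2)$, then the second variation of $\nu$ is positive on a space of dimension $k$.
\end{lemma}

\subsection{Brownian motion on the frame bundle}
Let $\cE=\mathrm{Hom}(\R^n,TM)$ and let $\cP\subset\cE$ be the bundle of orthonormal frames. We write $|A|$ for the Hilbert--Schmidt norm and
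\[
\|A\|=n^{-1/2}|A|
\]
for the normalised norm. \emph{Distances in a fibre of $\cE$, and in $O(n)$, are always measured with $\|\cdot\|$.} The group $O(n)$ acts isometrically on the right, and the fibres of $\cP$ have diameter $2$.

For $p\in\cP_x$, let $U_t$ be the horizontal Brownian motion with $U_0=p$. It is driven by $\sqrt2B_t$, where $B_t$ is a standard Brownian motion in $\R^n$ with filtration $\cF_t$. Its projection $X_t$ to $M$ has generator $\Delta$, and $\pt_t=U_tp^{-1}$ is parallel transport along $X$. The process started at $p\gamma$, $\gamma\in O(n)$, has the law of $U_t\gamma$. The process is reversible for the probability measure on $\cP$ built from $m$ and Haar measure.

We need the integration by parts formula of Bismut and Driver \cite{Bis,Dri}; see also \cite[Chapter 8]{Hsu}. Let $f=f(X_{t_1},\dots,X_{t_k})$ be a smooth cylinder function with $0<t_j\leq\tau$, and let $\chi\in C^1[0,\tau]$ satisfy $\chi(0)=1$. Since $\Ric=g$, the formula reads
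\[
p^{-1}\nabla_x\E_x f=\E\Big[\sum_j\chi(t_j)U_{t_j}^{-1}\nabla_jf-\frac{f}{\sqrt2}\int_0^\tau(\chi'+\chi)\,dB\Big].
\]
We always take $\chi(s)=\sinh(\tau-s)/\sinh\tau$, so that $0\leq\chi(s)\leq e^{-s}$ and $\chi(\tau)=0$. Then
\begin{equation}\label{Bismut}
p^{-1}\nabla_x\E_x f=\E\Big[fS_\tau+\sum_{t_j<\tau}\chi(t_j)U_{t_j}^{-1}\nabla_jf\Big],
\end{equation}
where
\[
S_\tau=\int_0^\tau w(s)\,dB_s,\qquad w(s)=\frac{e^{s-\tau}}{\sqrt2\sinh\tau},\qquad \E|S_\tau|^2=I_0(\tau):=\frac{n}{e^{2\tau}-1}.
\]

\subsection{The entropy of the heat kernel}
Taking $f=f(X_\tau)$ in (\ref{Bismut}) shows that $p^{-1}\nabla_x\log K_\tau(x,X_\tau)=\E[S_\tau\,|\,X_\tau]$. Hence the deficit in Fisher information,
\[
G(x,\tau):=I_0(\tau)-\int_M|\nabla_x\log K_\tau(x,y)|^2K_\tau(x,y)\,dm(y),
\]
satisfies
\begin{equation}\label{deficit}
G(x,\tau)=\E\big|S_\tau-\E[S_\tau\,|\,X_\tau]\big|^2\geq0.
\end{equation}
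Define
\[
H(x,t)=\int_MK_t(x,y)\log K_t(x,y)\,dm(y),\qquad H_0(t)=\int_t^\infty I_0=-\frac n2\log(1-e^{-2t}).
\]

\begin{lemma}\label{LemBudget}
For all $x\in M$ and $t>0$ we have $H(x,t)\leq H_0(t)$ and
\[
\int_0^t\E_x\,G(X_a,t-a)\,da\leq\Lambda.
\]
In particular $\Theta\leq1$.
\end{lemma}
\begin{proof}
Let $J(t)=-\partial_tH=\int|\nabla_y\log K_t|^2K_t\,dm(y)$. Bochner's formula gives
\[
J'=-2\int\big(|\Hess_y\log K_t|^2+|\nabla_y\log K_t|^2\big)K_t\,dm\leq-\frac2nJ^2-2J.
\]
Therefore
\begin{equation}\label{Jbound}
J(t)\leq I_0(t)\leq\frac n{2t},
\end{equation}
and integration from $t$ to $\infty$ gives $H\leq H_0$. The function $H_0-H$ satisfies $(\partial_t-\Delta_x)(H_0-H)=-G$. By the short-time asymptotics of the heat kernel,
\[
H(x,t)=\log\vol(M)-\frac n2\log(4\pi et)+o(1)\qquad(t\to0)
\]
uniformly in $x$, so $H_0-H\to\Lambda$ as $t\to0$. By Duhamel's formula, the integral in the statement equals $\Lambda-(H_0(t)-H(x,t))$.
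\end{proof}

\section{Estimates for stochastic parallel transport}\label{sec:3}

\subsection{The variance of the holonomy}
Define
\[
O_s(x,y)=\E_x[\pt_s\,|\,X_s=y]:T_xM\to T_yM.
\]
This map has operator norm at most one, and $K_sO_s$ is the heat kernel of the connection Laplacian on $TM$. The conditional variance of parallel transport is
\[
D(x,s)=\E_x|\pt_s-O_s(x,X_s)|^2=n-\int_MK_s|O_s|^2\,dm(y).
\]
Both $K_s$ and $K_sO_s$ solve the heat equation in each space variable. Hence, in either variable, $(\partial_s-\Delta)(K|O|^2)=-2K|\nabla O|^2$, and so
\begin{equation}\label{Dder}
\partial_sD=2\int K|\nabla_yO|^2\,dm(y),\qquad(\partial_s-\Delta_x)D=2\int K|\nabla_xO|^2\,dm(y).
\end{equation}
Fix $x$, and for $0\leq a<b$ put $V(a,b)=\E_xD(X_a,b-a)\geq0$. Writing $\nabla_1$ and $\nabla_2$ for derivatives in the two arguments of $O$, we get
\begin{equation}\label{Vder}
\partial_bV=2\E_x|\nabla_2O_{b-a}(X_a,X_b)|^2,\qquad-\partial_aV=2\E_x|\nabla_1O_{b-a}(X_a,X_b)|^2.
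\end{equation}
In particular $V(a,b)$ increases with the interval $[a,b]$. The trivial bound is $V\leq n$; the next lemma replaces $n$ by the entropy.

\begin{lemma}\label{LemVar}
If $0<\ell\leq\min(a,1)$ and $a<b\leq a+3\ell$, then $V(a,b)\leq C\Lambda$.
\end{lemma}
\begin{proof}
Start the process at any point $y$ and write $\E[S_\tau|X_\tau]=u(X_\tau)$, where $u:M\to\R^n$ is smooth. Since $\E u(X_\tau)=0$, It\^o's formula gives
\[
u(X_\tau)=\int_0^\tau A_r(X_r)U_r\,dB_r,\qquad A_r=\sqrt2\,d\big(e^{(\tau-r)\Delta}u\big).
\]
Conditional expectation minimises mean square error. So by (\ref{deficit}) and the It\^o isometry,
\[
G(y,\tau)=\int_0^\tau\E|w(r)U_r^{-1}-A_r(X_r)|^2\,dr\geq\int_0^\tau w(r)^2D(y,r)\,dr.
\]
Take $\tau=s+\ell$ with $s\leq4\ell$. As $D$ increases in time,
\[
G(y,s+\ell)\geq\frac{1-e^{-2\ell}}{4\sinh^2(5\ell)}D(y,s)\geq\frac{D(y,s)}{C\ell}.
\]
For every $a'\in[a-\ell,a]$ it follows that
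\[
V(a,b)\leq V(a',b)\leq C\ell\,\E_xG(X_{a'},b+\ell-a').
\]
Now average over $a'$ and apply Lemma \ref{LemBudget} with $t=b+\ell$.
\end{proof}

Lemma \ref{LemVar} does not cover intervals starting at time zero. This is the only place where the sectional curvature is used. For the rest of this section we assume
\begin{equation}\label{weakhyp}
n\geq3,\qquad\sec\geq-\kappa,\qquad\Theta(M)\geq n^{-1/2},
\end{equation}
and we write $\cL=\log(3+\kappa)\geq1$. Note that $\Lambda\leq\frac12\log n$.

\begin{lemma}\label{LemShort}
There is an absolute constant $C_0\geq1$ such that $D(x,s)\leq1$ for all $x\in M$ and $s\leq s_*:=(n(3+\kappa))^{-C_0}$.
\end{lemma}
\begin{proof}
The Einstein equation gives $|\sec|\leq k:=n(1+\kappa)$. Put $r_1=\frac14k^{-1/2}$ and $r_0=r_1/n$. By \cite[Theorem 4.3]{CGT}, every geodesic loop at $x$ has length at least
\[
r_0\Big(1+\frac{\widetilde V(r_0+r_1)}{\vol\, B(x,r_1)}\Big)^{-1},
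\]
where $\widetilde V(r)$ is the volume of the $r$-ball in $T_xM$ for the pulled-back metric. Let $\omega_n$ be the volume of the Euclidean unit ball. Bishop's inequality gives $\widetilde V(r_0+r_1)\leq e\,\omega_nr_1^n$. The Bishop--Gromov inequality, comparing with the sphere of radius $\sqrt{n-1}$, gives
\[
\vol\, B(x,r_1)\geq\frac{\Theta(M)}{\Theta(\mathbb S^n)}\cdot\frac12\omega_nr_1^n\geq\frac{\omega_nr_1^n}{2\sqrt n}.
\]
Hence the injectivity radius exceeds $r:=cn^{-3/2}k^{-1/2}$.

Let $\Sigma(y):T_xM\to T_yM$ be radial parallel transport multiplied by a cut-off function which is supported in $B(x,r)$ and equals one at $x$. In a unit direction, the covariant derivative of radial transport is an integral of curvature against a Jacobi field, and has operator norm at most $Ckr\leq C/r$. We can thus arrange that $|\Sigma|^2\leq n$ and $|\nabla\Sigma|\leq Cn/r$. The function
\[
\psi(s)=\E_x\langle\pt_s,\Sigma(X_s)\rangle=\int\langle K_sO_s,\Sigma\rangle\,dm
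\]
has $\psi(0)=n$. By (\ref{Dder}) and the Cauchy--Schwarz inequality,
\[
-\psi'(s)=\int\langle\nabla(K_sO_s),\nabla\Sigma\rangle\,dm\leq\frac{Cn}{r}\Big(\sqrt{nJ(s)}+\sqrt{\partial_sD}\Big).
\]
Integrating, and using (\ref{Jbound}) and $D\leq n$, we find
\[
D(x,s)\leq\E_x|\pt_s-\Sigma(X_s)|^2\leq2(n-\psi(s))\leq Cn^2r^{-1}\sqrt s.
\]
The lemma follows.
\end{proof}

\subsection{Discretising the transport}
Fix $p\in\cP_x$ and $t\in[1,4\log n]$. Given a partition $0=t_0<t_1<\dots<t_{N+1}=t$, set $O^j=O_{t_j-t_{j-1}}(X_{t_{j-1}},X_{t_j})$. By the Markov property,
\begin{equation}\label{Fdef}
F:=\E[U_t\,|\,X_{t_1},\dots,X_{t_{N+1}}]=O^{N+1}\cdots O^1p.
\end{equation}
We show that $F$ is close to $U_t$ and hardly depends on the intermediate points. Write $\nabla_jF$ for its derivative with respect to $X_{t_j}$.

\begin{proposition}\label{PropDisc}
There is an absolute constant $C_1$ such that, with $\vartheta=C_1\cL(\log n)^2/n$, some partition satisfies
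\[
\E\|U_t-F\|^2\leq\vartheta\qquad\text{and}\qquad\int_0^t\E\Big(\sum_{j:\,a<t_j<t}e^{a-t_j}\|\nabla_jF\|\Big)^2da\leq\vartheta.
\]
\end{proposition}
\begin{proof}
Let $s_0=s_*/2$, and define $\ell_j=\min(s_j,1)$ and $s_{j+1}=s_j+\ell_j$. Let $N$ be the largest index with $s_N\leq t$, so that $1\leq N\leq C\cL\log n$. Since $s_{j+1}-s_{j-1}\leq3\ell_{j-1}$, Lemmas \ref{LemVar} and \ref{LemShort} give
\begin{equation}\label{Vwindows}
V(0,s_1)\leq1,\qquad V(s_{j-1},s_{j+1})\leq C\log n\quad(j\geq1).
\end{equation}
Choose $t_j$ uniformly at random in $(s_{j-1},s_j)$ for $1\leq j\leq N$, independently of each other and of the path.

Given the points $X_{t_j}$, the segments of the path are independent. Revealing them one at a time gives a martingale from $F$ to $U_t$, whose $j$th step replaces $O^j$ by parallel transport along the $j$th segment. All the other factors have operator norm at most one. So for every choice of the $t_j$,
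\[
n\,\E\|U_t-F\|^2\leq\sum_{j=1}^{N+1}V(t_{j-1},t_j)\leq CN\log n.
\]

For $1\leq j\leq N$, only $O^j$ and $O^{j+1}$ depend on $X_{t_j}$, and (\ref{Vder}) gives
\[
n\,\E\|\nabla_jF\|^2\leq\partial_bV(t_{j-1},t_j)-\partial_aV(t_j,t_{j+1}).
\]
The average of the right-hand side over $t_j$ is at most
\[
\ell_{j-1}^{-1}\big(V(t_{j-1},s_j)+V(s_{j-1},t_{j+1})\big)\leq C\ell_{j-1}^{-1}\log n,
\]
by (\ref{Vwindows}). Suppose that $a\in(s_{i-1},s_i]$ with $2\leq i\leq N$, or that $a\in[0,s_1]$ and $i=1$. Only indices $j\geq i$ can have $t_j>a$, and
\[
\sum_{j\geq i}\min(1,e^{s_i-s_{j-1}})\,\ell_{j-1}^{-1/2}\leq C\ell_{i-1}^{-1/2}.
\]
By Minkowski's inequality, the integrand in the statement has average at most $C\log n/(n\ell_{i-1})$ over the random partition. The $i$th interval has length at most $2\ell_{i-1}$, and the integrand vanishes for $a>s_N$. The integral therefore has average at most $CN\log n/n$, and some partition does at least as well.
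\end{proof}

\subsection{The information carried by the holonomy}
Keep the partition of Proposition \ref{PropDisc}. Conditionally on the path, let $Z$ be a standard Gaussian vector in the Euclidean space $(\cE_{X_t},\|\cdot\|)$. For $\sigma>0$, put
\[
Y=F+\sigma Z\in\cE.
\]
Thus $Y$ records the endpoint $X_t$ exactly, and $F$ with resolution $\sigma$. We write $\cI(\cdot\,;\cdot)$ for mutual information.

\begin{proposition}\label{PropInfo}
For $0\leq s<t$ we have
\begin{align}
\cI(\cF_s;Y)&\leq H_0(t-s)+\vartheta/\sigma^2,\label{info1}\\
\cI(F;Y\,|\,X_t)&\leq\Lambda+\vartheta/\sigma^2.\label{info2}
\end{align}
\end{proposition}
\begin{proof}
For $a\in(t_{i-1},t_i)$, the conditional law of $Y$ given $\cF_a$ has a smooth positive density $q(a,X_a;\cdot)$ on $\cE$, in which $X_{t_1},\dots,X_{t_{i-1}}$ appear as parameters. It has Gaussian decay along the fibres, and it is a continuous martingale in $a\in[0,t)$. It\^o's formula for $q\log q$ gives
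\begin{equation}\label{deBruijn}
\cI(\cF_s;Y)=\int_0^s\E|\nabla\log q(a,X_a;Y)|^2\,da,
\end{equation}
where the gradient is taken in $X_a$.

Let $\varphi\in C_c^\infty(\cE)$ and let $f=\E_Z\varphi(F+\sigma Z)$. For $j\leq N$, Gaussian integration by parts gives $\nabla_jf=\sigma^{-1}\E_Z[\varphi(Y)\langle Z,\nabla_jF\rangle]$, the inner product being that of $\|\cdot\|$. Apply (\ref{Bismut}) to the path after time $a$, with $\tau=t-a$. As $\varphi$ is arbitrary, we obtain
\[
U_a^{-1}\nabla\log q(a,X_a;Y)=\E\Big[S_\tau+\frac1\sigma\sum_{a<t_j<t}\chi(t_j-a)U_{t_j}^{-1}\langle Z,\nabla_jF\rangle\,\Big|\,\cF_a,Y\Big].
\]
The two terms inside the expectation are orthogonal in $L^2$, because $Z$ has mean zero given the path. Hence
\begin{equation}\label{Fisher}
\E|\nabla\log q(a,X_a;Y)|^2\leq I_0(t-a)+\frac1{\sigma^2}\E\Big(\sum_{a<t_j<t}e^{a-t_j}\|\nabla_jF\|\Big)^2.
\end{equation}
Together with (\ref{deBruijn}) and Proposition \ref{PropDisc}, this proves (\ref{info1}).

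The analogue of (\ref{deBruijn}) for the endpoint alone is
\[
\cI(\cF_s;X_t)=\int_0^s\big(I_0(t-a)-\E\,G(X_a,t-a)\big)\,da.
\]
Take $s=t_N$. Then $F$ is determined by $\cF_s$ and $X_t$, and $Y$ depends on these only through $F$. By the chain rule,
\[
\cI(F;Y|X_t)=\cI(\cF_s;Y)-\cI(\cF_s;X_t)\leq\int_0^s\E\,G(X_a,t-a)\,da+\frac{\vartheta}{\sigma^2}.
\]
Lemma \ref{LemBudget} now gives (\ref{info2}).
\end{proof}

\section{A pseudometric on the frame bundle}\label{sec:4}

From now on we fix $\varepsilon\in(0,1)$, assume (\ref{hyp}), and take $n$ large. The notation $o(1)$ stands for a quantity bounded in absolute value by a function of $n$ and $\varepsilon$ alone which tends to zero as $n\to\infty$. Set
\[
\sigma=n^{-\frac12+\frac\varepsilon3}\sqrt{\cL},\qquad\rho=\sigma\log n,\qquad T=2\log n.
\]
Then (\ref{weakhyp}) holds, and
\begin{equation}\label{params}
\vartheta/\sigma^2=o(1),\qquad e^{\Lambda}\leq n^{-2\varepsilon/3}\sigma^{-1}.
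\end{equation}
For $p\in\cP$, let $\Phi_t(p)$ be the law of $U_t+\sigma Z$ and let $\mu_p$ be the law of $U_T$, when $U_0=p$. Define
\[
d(p,q)=\TV\big(\Phi_T(p),\Phi_T(q)\big),
\]
where $\TV\in[0,1]$ is the total variation distance. This is an $O(n)$-invariant pseudometric on $\cP$. We will use the fact that Gaussians of covariance $\sigma^2\,\mathrm{Id}$ centred at $u$ and $u'$ are at total variation distance at most $\|u-u'\|/\sigma$. Also, by Lemma \ref{LemBudget} and Pinsker's inequality,
\begin{equation}\label{mixing}
\TV\big(K_t(x,\cdot)\,m,\,m\big)=o(1)\qquad\text{for all }x\in M,\ t\geq\log n.
\end{equation}

\subsection{Invariance along Brownian paths}

\begin{lemma}\label{LemInv}
The pseudometric $d$ is continuous. There is a positive $\eta=o(1)$ such that, for every $p\in\cP$,
\[
\Prob_p\big(d(U_s,p)\leq\eta\text{ for all }s\in[0,T]\big)\geq1-\eta.
\]
\end{lemma}
\begin{proof}
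Let $F_k$ be given by (\ref{Fdef}) for the partition of $[0,T]$ into $2^k$ equal parts. The law of $F_k+\sigma Z$ has a density which is continuous in $p$, so this law is continuous in total variation. The continuous functions $p\mapsto\E_p\|U_T-F_k\|^2$ decrease to zero by martingale convergence, hence uniformly by Dini's theorem. So $\Phi_T$ is continuous, and therefore $d$ is too.

Write $h=\log n=T/2$. Apply (\ref{info1}) with total time $t+s$, and then Pinsker's inequality. Replacing $F$ by $U_{t+s}$ costs at most $2\sqrt\vartheta/\sigma$ in expected total variation. We obtain
\begin{equation}\label{forget}
\E_p\,\TV\big(\Phi_t(U_s),\Phi_{t+s}(p)\big)=o(1)\qquad(t\geq h,\ t+s\leq4h)
\end{equation}
for every $p$.

Next we show that $\Phi_t$ is nearly independent of $t$. Give $U_0$ the reversible distribution and let $0\leq s\leq h$. Interchanging $U_0$ and $U_s$ in (\ref{forget}) gives $\E\,\TV(\Phi_h(U_0),\Phi_{h+s}(U_s))=o(1)$. Since $\E[\Phi_{h+s}(U_s)|U_0]=\Phi_{h+2s}(U_0)$, convexity yields
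\[
\E\,\TV\big(\Phi_h(U_0),\Phi_{h+2s}(U_0)\big)=o(1).
\]
By equivariance, the quantity being averaged depends only on the base point of $U_0$. By (\ref{mixing}) we may therefore replace $U_0$ by the position at time $h$ of the process started at any $p$. Using convexity again,
\begin{equation}\label{stationary}
\TV\big(\Phi_T(p),\Phi_t(p)\big)=o(1)\qquad\text{for all }p\in\cP,\ t\in[T,2T].
\end{equation}

Finally, $\Phi_{2T-s}(U_s)$ is a measure-valued martingale. So
\[
s\mapsto\TV\big(\Phi_{2T-s}(U_s),\Phi_{2T}(p)\big),\qquad s\in[0,T],
\]
is a non-negative submartingale. Its terminal mean is $o(1)$ by (\ref{forget}), and it differs from $d(U_s,p)$ by $o(1)$ by (\ref{stationary}). Doob's maximal inequality over a countable dense set of times, together with the continuity of $d$, completes the proof.
\end{proof}

\subsection{Removing the noise}
The noise $\sigma Z$ is typically much longer than a frame, as the fibres of $\cE$ have dimension $n^2$. It can nevertheless be removed, because $U_T$ is concentrated near a small set.

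\begin{lemma}\label{LemNet}
Let $p\in\cP$ and $1\leq L\leq(\log n)^{3/2}$. There is a measurable family of non-empty sets $A(z)\subset\cE_z$, $z\in M$, each with at most $2e^L$ points, such that
\[
\Prob_p\big(\mathrm{dist}(U_T,A(X_T))\leq\rho/10\big)\geq1-\frac{\Lambda+1}{L}-o(1).
\]
\end{lemma}
\begin{proof}
Take $F$ and $Y$ as in Proposition \ref{PropInfo} with $t=T$, and let $\pi_z$ be the law of $F$ given $X_T=z$. For $u\in\cE_z$ define
\[
\beta(u)=\int\exp\Big(-\frac{\|u-u'\|^2}{8\sigma^2}\Big)\,d\pi_z(u')\leq1.
\]
We claim that $\E[-\log\beta(F)]\leq\cI(F;Y|X_T)$. This is a case of an inequality of Haussler and Opper \cite{HO}, and the proof is short. Condition on $X_T=z$, let $\phi_u$ be the density of $u+\sigma Z$, and put $\bar\phi=\int\phi_u\,d\pi_z$ and $\zeta=\int\sqrt{\phi_u}\,d\pi_z$. The random variable $(\bar\phi/(\zeta\sqrt{\phi_F}))(Y)$ has mean one. Two applications of Jensen's inequality give
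\[
\E\log\frac{\bar\phi}{\phi_F}(Y)\leq\E\log\frac{\zeta}{\sqrt{\phi_F}}(Y)\leq\E\log\int\zeta\sqrt{\phi_F}=\E\log\beta(F),
\]
which proves the claim.

By (\ref{info2}) and Markov's inequality, $\beta(F)>e^{-L}$ with probability at least $1-(\Lambda+1)/L$. Let $R=\sigma\sqrt{8(L+1)}$. If $\beta(u)>e^{-L}$, then the ball of radius $R$ about $u$ has $\pi_z$-measure at least $e^{-L}-e^{-L-1}\geq\frac12e^{-L}$. So a subset of the open set $\{\beta>e^{-L}\}\subset\cE_z$ whose points are more than $2R$ apart has at most $2e^L$ elements. Choose such a set $A(z)$ greedily from a fibrewise dense sequence of sections, taking $A(z)=\{0\}$ if the open set is empty. This choice is measurable, and every point with $\beta>e^{-L}$ lies within $2R$ of $A(z)$. It remains to note that $\|U_T-F\|\leq\sigma$ with probability $1-o(1)$, and that $2R+\sigma\leq\rho/10$ for large $n$.
\end{proof}

For $B\subset\cP$, let $B^r$ be the set of points of $\cE$ which lie within distance $r$ of a point of $B$ in the same fibre.

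\begin{lemma}\label{LemDecode}
After increasing $\eta=o(1)$, the following hold for all $p,q\in\cP$.
\begin{enumerate}[(a)]
\item For every Borel set $B\subset\cP$ we have $\mu_p(B)\leq\mu_q(B^\rho)+d(p,q)+\eta$.
\item There is a $\gamma\in O(n)$ with $d(p\gamma,q)\leq\eta$. If $d(p,q)\leq\frac12$, then $\gamma$ can be chosen with $\|\gamma-1\|\leq\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $L=(\log n)^{3/2}$, and let $A(z)$ be the union of the sets given by Lemma \ref{LemNet} for $p$ and for $q$. Let $\hat u$ be the point of $A(X_T)$ nearest to $U_T+\sigma Z$. This is the same function of $U_T+\sigma Z$ whether the process starts at $p$ or at $q$. If $u$ is the point of $A(X_T)$ nearest to $U_T$, then
\[
\|U_T-\hat u\|^2-\|U_T-u\|^2\leq2\sigma\langle Z,\hat u-u\rangle.
\]
By a union bound, with probability at least $1-4e^{-L}$ we have $\langle Z,u'-u\rangle\leq2\sqrt L\|u'-u\|$ for all $u'\in A(X_T)$. In that case
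\[
\|U_T-\hat u\|\leq\|U_T-u\|+4\sigma\sqrt L.
\]
So, for either starting point, $\|U_T-\hat u\|\leq\rho/2$ with probability $1-o(1)$. Comparing the probabilities of the event $\{\hat u\in B^{\rho/2}\}$ under $\Phi_T(p)$ and $\Phi_T(q)$ proves (a).

For (b), let $B_p=\{p':d(p',p)\leq\eta\}$, so that $\mu_p(B_p)\geq1-\eta$ by Lemma \ref{LemInv}. By (\ref{mixing}), the projections of $B_p$ and $B_q$ to $M$ both have measure $1-o(1)$. Hence there are $p'\in B_p$ and $q'\in B_q$ in a common fibre. If $d(p,q)\leq\frac12$, then (a) gives $\mu_q(B_p^\rho)\geq\frac12-2\eta>\eta$, and we can also require $\|p'-q'\|\leq\rho$. Writing $q'=p'\gamma$, we have
\[
d(p\gamma,q)\leq d(p\gamma,p'\gamma)+d(q',q)\leq2\eta.
\]
We now replace $\eta$ by $2\eta$.
\end{proof}

\subsection{The role of simple connectivity}
Fix $p_0\in\cP$ and define
\[
\Gamma(\theta)=\{\gamma\in O(n):d(p_0\gamma,p_0)\leq\theta\},\qquad\Omega=\{p\in\cP:d(p,p_0)<3\eta\}.
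\]
By the invariance of $d$,
\[
\Gamma(\theta)^{-1}=\Gamma(\theta),\qquad\Gamma(\theta)\Gamma(\theta')\subset\Gamma(\theta+\theta').
\]
These sets make up the approximate group described in the introduction. The next result uses only the continuity and invariance of $d$, Lemma \ref{LemDecode}(b), and $\eta\leq\frac1{10}$.

\begin{proposition}\label{PropTop}
Suppose that $M$ is simply connected, and let $\delta>0$. Then at least one of the following holds.
\begin{enumerate}[(i)]
\item The connected component of $p_0$ in $\Omega$ meets each fibre of $\cP$ in a set of diameter at most $\delta$.
\item The set $\Gamma(6\eta)$ contains at least $\delta/(32\rho)$ elements at mutual distances at least $4\rho$.
\end{enumerate}
\end{proposition}
\begin{proof}
An $r$-\emph{chain} is a finite sequence whose consecutive terms are at distance at most $r$. The $r$-\emph{classes} of a set are the equivalence classes for the relation of being joined by an $r$-chain in that set. Let $N(r)$ be the number of $r$-classes of $\Gamma(\eta)$. By compactness it is a positive integer, and it is non-increasing in $r$. Put $r_j=4\rho(j+1)$. Let $k\geq0$ be the first index with $N(r_k)=N(r_{k+1})$, and set $r=r_k$.

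\emph{Step 1: the $r$-classes are robust.} By Lemma \ref{LemDecode}(b), each point of $\Gamma(5\eta)$ lies within $\rho$ of $\Gamma(\eta)$. Suppose that $\Gamma(\eta)\subset Q\subset\Gamma(5\eta)$. Then every $r$-class of $Q$ meets $\Gamma(\eta)$. If two points of $\Gamma(\eta)$ are joined by an $r$-chain in $Q$, then they are joined by an $(r+2\rho)$-chain in $\Gamma(\eta)$. By the choice of $r$, they are then joined by an $r$-chain in $\Gamma(\eta)$. So all inclusions between such sets $Q$ induce bijections of $r$-classes.

For $x\in M$, let $Q_x(\theta)=\{p\in\cP_x:d(p,p_0)\leq\theta\}$. By Lemma \ref{LemDecode}(b) there is a $p_x\in Q_x(\eta)$. Under the isometry $\gamma\mapsto p_x\gamma$ from $O(n)$ to $\cP_x$, we have
\[
\Gamma(\eta)\subset Q_x(2\eta),\qquad Q_x(3\eta)\subset\Gamma(4\eta),\qquad Q_x(4\eta)\subset\Gamma(5\eta).
\]
Hence all inclusions between sets lying between $Q_x(2\eta)$ and $Q_x(4\eta)$ also induce bijections of $r$-classes.

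\emph{Step 2: the $r$-classes form a covering space.} Let $\widehat M$ be the set of pairs consisting of a point $x\in M$ and an $r$-class of $Q_x(3\eta)$. Near a given $x$, identify the fibres of $\cP$ isometrically by means of a local section. By the continuity of $d$, all $x'$ close to $x$ satisfy
\[
Q_x(2\eta)\subset Q_{x'}(3\eta)\subset Q_x(4\eta).
\]
By Step 1, this labels the fibre of $\widehat M$ over $x'$ by the $r$-classes of $Q_x(4\eta)$. The label of the class of $p\in\Omega$ is a locally constant function of $p$, since nearby points are within distance $r$ of each other in the trivialisation. Moreover $\Omega$ is open, and every class over $x'$ meets $Q_{x'}(2\eta)\subset\Omega$. So the transition maps between two such labellings are locally constant. Thus $\widehat M\to M$ is a covering and the natural map $\Omega\to\widehat M$ is continuous.

Since $M$ is simply connected, the covering is trivial. The component of $p_0$ in $\Omega$ therefore meets each fibre inside a single $r$-class. If (i) fails, then some $Q_x(3\eta)$, and hence $\Gamma(4\eta)$, contains an $r$-chain whose endpoints are more than $\delta$ apart.

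\emph{Step 3: counting.} Let $b_0$ be the first point of this chain in $\Gamma(4\eta)$. For each integer $i$ with $0\leq i\leq\delta/(4r)$, let $b_i$ be the first point of the chain with $\|b_i-b_0\|\geq4ri$. Then $\|b_i-b_0\|\leq4ri+r$. This gives at least $\delta/(4r)$ points at mutual distances at least $3r$.

For each $j<k$ we have $N(r_j)>N(r_{j+1})$, so two points of $\Gamma(\eta)$ are at a distance lying in $(r_j,r_{j+1}]$. Their quotient $a_j\in\Gamma(2\eta)$ satisfies $r_j<\|a_j-1\|\leq r_{j+1}$. Let $\mathcal A$ consist of the identity and the $a_j$ with $j$ even. It has at least $(k+1)/2=r/(8\rho)$ elements. They all lie within $r$ of the identity, and their mutual distances exceed $4\rho$.

The products $ab_i$ with $a\in\mathcal A$ lie in $\Gamma(6\eta)$. The distance on $O(n)$ is bi-invariant. So two products with the same $i$ are more than $4\rho$ apart, and two with different $i$ are at least $3r-2r\geq4\rho$ apart. There are at least $\delta/(32\rho)$ of them, which proves (ii).
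\end{proof}

\section{Proofs of Theorems \ref{ThmMain} and \ref{ThmFS}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We keep the notation of Section \ref{sec:4}. Let $x\in M$ and $p_0\in\cP_x$ be arbitrary, and apply Proposition \ref{PropTop} with $\delta=n^{-\varepsilon/6}$.

We first rule out alternative (ii). Apply Lemma \ref{LemNet} to $p_0$ with
\[
L=\Lambda+\frac\varepsilon3\log n\leq\log n,
\]
and let $B$ be the set of frames within $\rho/10$ of the resulting sets $A(z)$. For large $n$ we have $\mu_{p_0}(B)\geq\varepsilon/4$. If $\gamma\in\Gamma(6\eta)$, then Lemma \ref{LemDecode}(a) gives
\[
\Prob_{p_0}(U_T\gamma\in B^\rho)=\mu_{p_0\gamma}(B^\rho)\geq\frac\varepsilon4-7\eta\geq\frac\varepsilon5.
\]
Let $\gamma$ run over the separated set in (ii). Each fibre of $B^\rho$ is covered by $2e^L$ balls of radius $11\rho/10$, and each such ball contains at most one of the frames $U_T\gamma$. Summing over $\gamma$ and using (\ref{params}), we find
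\[
\frac\varepsilon5\cdot\frac{n^{-\varepsilon/6}}{32\,\sigma\log n}\leq2e^L\leq\frac{2n^{-\varepsilon/3}}{\sigma}.
\]
This is false for large $n$.

So alternative (i) holds. By Lemma \ref{LemInv}, with probability at least $1-\eta$ the continuous path $(U_s)_{s\leq T}$ stays in $\Omega$, and hence in the component of $p_0$. Let $U'_T$ be a copy of $U_T$ which has the same base point and is conditionally independent of $U_T$ given $X_T$. Then $\|U_T-U_T'\|\leq\delta$ with probability at least $1-2\eta$. Consequently
\begin{equation}\label{Dsmall}
D(x,T)=\frac n2\,\E\|U_T-U_T'\|^2\leq\frac n2(\delta^2+8\eta)=o(1)\,n
\end{equation}
for every $x\in M$.

It remains to convert (\ref{Dsmall}) into a statement about eigenvalues. Let $\xi_i\geq0$ be the eigenvalues of $\nabla^*\nabla$ on one-forms, so that
\[
\sum_ie^{-2t\xi_i}=\iint K_t^2|O_t|^2\,dm\,dm.
\]
Since $|O_T|^2\leq n$, the Cauchy--Schwarz inequality and (\ref{Dsmall}) give
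\begin{equation}\label{tracelow}
\sum_ie^{-2T\xi_i}\geq\frac1n\Big(\iint K_T|O_T|^2\,dm\,dm\Big)^2\geq(1-o(1))\,n.
\end{equation}
For an upper bound we use Wang's Harnack inequality \cite{Wang} (see also \cite[Section 5.6]{BGL}). When $\Ric\geq g$ it states that
\[
\big(e^{t\Delta}f(x)\big)^2\leq e^{t\Delta}(f^2)(y)\exp\Big(\frac{\mathrm{dist}(x,y)^2}{e^{2t}-1}\Big).
\]
By Myers' theorem $\mathrm{dist}(x,y)^2\leq\pi^2n$. Integrating in $y$ with $t=T/2=\log n$ shows that $\int K_{T/2}(x,\cdot)^2\,dm\leq2$ for large $n$. Hence
\begin{equation}\label{traceup}
\sum_ie^{-T\xi_i}\leq2n.
\end{equation}
By (\ref{traceup}), the eigenvalues $\xi_i>\varepsilon$ contribute at most $2ne^{-\varepsilon T}=2n^{1-2\varepsilon}$ to the sum in (\ref{tracelow}). So at least $(1-o(1))n$ of the $\xi_i$ lie in $[0,\varepsilon]$.

The Hodge Laplacian on one-forms is $\nabla^*\nabla+1$, and it preserves the decomposition into exact and coclosed forms. A coclosed form $\alpha$ satisfies
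\[
0\leq2\int|\mathrm{Sym}\nabla\alpha|^2=\int|\nabla\alpha|^2-\int|\alpha|^2.
\]
As $\varepsilon<1$, the eigenforms we have found are therefore exact. They are the differentials of eigenfunctions of $-\Delta$ with eigenvalues $1+\xi_i\leq1+\varepsilon$, and these eigenvalues exceed $1$ by the Lichnerowicz bound. For $n\geq n_0(\varepsilon)$ there are at least $(1-\varepsilon)n$ of them. The assertions about instability follow from Lemma \ref{LemCHI} and the theorem of Kr\"oncke quoted in Section \ref{sec:2.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFS}]
For each $\varepsilon\in(0,1)$ and all $n\geq n_0(\varepsilon)$, Theorem \ref{ThmMain} gives
\[
\nu_n\leq\left(-\tfrac12+\varepsilon\right)\log n+\tfrac12\log\log(3+\kappa_n).
\]
The last term is $o(\log n)$, and $\varepsilon$ is arbitrary, so the upper bound follows. For even $n\geq4$, the Fubini--Study metric has positive curvature and is not linearly unstable. It is therefore a competitor in the definition of $\nu_n$, and (\ref{FS}) gives $\nu_n\geq-\frac12\log n-C$.
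\end{proof}

\end{document}
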